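\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Rib}{Rib}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cT}{\mathcal T}
\newcommand{\bC}{\mathbb C}
\newcommand{\bE}{\mathbb E}
\newcommand{\bR}{\mathbb R}
\newcommand{\bw}{\mathbf w}
\newcommand{\hV}{\widehat V}
\newcommand{\ov}{\overline}

\begin{document}

\title{Intersection of parabolic subgroups and ribbons in arbitrary Artin groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
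We prove that, in any Artin group of finite or infinite rank, every double coset of two standard parabolic subgroups contains a ribbon for which the corresponding intersection is standard. In particular, Godelle's ribbon conjecture holds.
\end{abstract}

\noindent{\bf MSC 2020 classification}: 20F36, 20F65, 18G80.

\section{Introduction}
Let $\Gamma=(V,E,m)$ be an {\it Artin graph}: a simplicial graph, possibly infinite, each of whose edges $\{s,t\}$ has an integer label $m_{s,t}\geq2$. Put $m_{s,t}=\infty$ if $s\neq t$ span no edge. The {\it Artin group} of $\Gamma$ is
$$G=\langle\,V\mid \underbrace{sts\cdots}_{m_{s,t}}=\underbrace{tst\cdots}_{m_{s,t}}\ \text{ for }\{s,t\}\in E\,\rangle,$$
and adding the relations $s^2=1$ gives the {\it Coxeter group} $W$. A set $X\subseteq V$ generates subgroups $G_X$ and $W_X$. The conjugates of $G_X$ are the {\it parabolic subgroups} of {\it rank} $|X|$. We call $X$ {\it spherical} if $W_X$ is finite, and then $\Delta_X\in G_X$ is the positive lift of the longest element of $W_X$.

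Two parabolic subgroups are known to have parabolic intersection when $\Gamma$ is finite and:
\begin{enumerate}
\item of spherical type \cite{CGGW}, right-angled \cite{DKR}, of large type \cite{CMV}, two-dimensional and $(2,2)$-free \cite{Blu}, or of type $\tilde A_n$ or $\tilde C_n$ \cite{Hae};
\item of FC-type, provided that one of the subgroups is of spherical type \cite{MW,MPV};
\item even and of FC-type, by Antol\'in and Foniqi \cite{AF};
\item arbitrary, by a preprint of OpenAI from September 2026 \cite{O1}.
\end{enumerate}

For Coxeter groups one knows which parabolic subgroup appears, and why. If $w$ is the shortest element of $W_XwW_Y$, then $W_X\cap wW_Yw^{-1}=W_{X\cap wYw^{-1}}$ \cite{Sol}, and $w$ factors into explicit elementary conjugations. In an Artin group these elementary conjugations are the ribbons.

Call distinct vertices $s,t$ {\it neighbours} if $m_{s,t}\neq2$. The words {\it connected} and {\it component} will always refer to this relation. Let $Z\subseteq V$ and $t\in V-Z$, and suppose that the component $K$ of $t$ in $Z\cup\{t\}$ is spherical. Then $\Delta_K\Delta_{K-\{t\}}^{-1}$ conjugates $Z$ onto a set $Z'\subseteq Z\cup\{t\}$, and it is called an {\it elementary ribbon from $Z$ to $Z'$}. A {\it ribbon from $Z$ to $Z'$} is a product $r=r_k\cdots r_1$, $k\geq 0$, for which there are sets $Z=Z_0,\dots,Z_k=Z'$ such that each $r_i$ is an elementary ribbon from $Z_{i-1}$ to $Z_i$, or the inverse of one from $Z_i$ to $Z_{i-1}$. Thus $rZr^{-1}=Z'$.

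Our main result has no hypothesis on $\Gamma$.

\begin{thm}\label{thm: main}
Let $\Gamma$ be any Artin graph and let $X,Y\subseteq V$. Every double coset $G_XgG_Y$ contains an element $r$ such that
$$G_X\cap rG_Yr^{-1}=G_{X\cap rYr^{-1}}$$
and $r$ is a ribbon from $Y\cap r^{-1}Xr$ to $X\cap rYr^{-1}$. In particular, any two parabolic subgroups of $G$ intersect in a parabolic subgroup.
\end{thm}

This goes beyond \cite{O1} in two ways: the representative is a ribbon, and $V$ may be infinite. The first is the substantial one. It contains the following statement, which we prove on the way.

\begin{thm}\label{thm: ribbon}
Let $\Gamma$ be any Artin graph, $X,Z\subseteq V$ and $g\in G$. Then $gG_Zg^{-1}\leqslant G_X$ if and only if $g=ar$, where $a\in G_X$ and $r$ is a ribbon from $Z$ to a subset of $X$.
\end{thm}

This is the ribbon property conjectured by Godelle \cite{Go3}. It was proved for spherical type \cite{Par,Go1}, for FC-type \cite{Go2} and in dimension two \cite{Go3}, and it serves as a hypothesis in work such as \cite{Cum}. We know of no earlier proof in general. As consequences, we describe the normalizers of parabolic subgroups and show that parabolic subgroups are closed under taking roots (Corollary \ref{cor: normalizer}). We also treat intersections of infinite families (Corollary \ref{cor: arbitrary}).

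The framework of the proof comes from \cite{O1,O2}. One adds a vertex to $\Gamma$, lets $G$ act on a category of the kind constructed by Heng and Licata \cite{HL}, and uses the layers of one object to give a harmonic height to each spherical coset. Lemma \ref{lem: null}, Theorem \ref{thm: minima}(i) and the first assertion of Corollary \ref{cor: path} are versions of results in those papers. We prove them in the form that we need.

The new ingredient is Proposition \ref{prop: descent}: a spherical coset with a lower subcoset has a unique direction of steepest descent, much as an unstable vector does in Kempf's theory \cite{Kem}. Uniqueness makes the descent equivariant. Hence a subgroup that fixes two spherical cosets fixes a path between them, and the ribbon can be read off along this path.

Section \ref{sec: layers} constructs the action and Section \ref{sec: heights} studies the heights. Theorems \ref{thm: main} and \ref{thm: ribbon} are proved in Section \ref{sec: intersection}. Their proofs use no result of \cite{O1,O2}.

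\section{Notation}\label{sec: notation}
For $Y\subseteq V$, let $\partial Y$ be the set of vertices outside $Y$ with a neighbour in $Y$, and let $\ov Y=Y\cup\partial Y$. For $w\in W$, we write $\ell(w)$ for its length and $\bw\in G$ for the positive lift of a reduced word. We will use the following known facts, in which $T$ is a spherical set.
\begin{enumerate}
\item[(F1)] $G_X$ is the Artin group of the subgraph induced by $X$, and $G_X\cap G_Y=G_{X\cap Y}$ \cite{VdL}. The infinite case follows by taking direct limits.
\item[(F2)] Order a coset $gG_T$ by $h\leq k$ if $h^{-1}k$ is a positive word in $T$. This is a lattice with finite intervals, and $hs\vee ht=h\Delta_{\{s,t\}}$ for $s,t\in T$ \cite{BS}.
\item[(F3)] Two parabolic subgroups of $G_T$ intersect in a parabolic subgroup of $G_T$ \cite[Theorem 9.5]{CGGW}.
\item[(F4)] Theorem \ref{thm: ribbon} holds for $G_T$, by \cite{Go1} and \cite[Theorem 5.1]{Par}.
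\end{enumerate}
Some authors also allow factors $\Delta_K$ with $K\subseteq Z_i$ in a ribbon. In (F4) these can be moved to the left and absorbed in $a$.

For finite $V$, let $\bR^V$ have basis $(\alpha_s)$ and the symmetric form with $(\alpha_s,\alpha_s)=2$ and $(\alpha_s,\alpha_t)=-2\cos(\pi/m_{s,t})$. The group $G$ acts through $W$, by $sx=x-(x,\alpha_s)\alpha_s$. The coordinates of $x$ are denoted $x_t$, and inequalities between vectors are coordinatewise.

If $T$ is spherical, the form is positive definite on $\bR^T$, and the basis $(\omega_t^T)$ of $\bR^T$ dual to $(\alpha_t)_{t\in T}$ consists of non-negative vectors. The orthogonal projection
$$p_T(x)=x-\sum_{t\in T}(x,\alpha_t)\,\omega^T_t$$
kills $\bR^T$ and changes only the coordinates in $T$. It satisfies $p_T(\alpha_t)\geq\alpha_t$ for $t\notin T$, with equality if $t\notin\ov T$.

\begin{lem}\label{lem: PF}
Let $K$ be connected and let $x\geq0$ satisfy $(x,\alpha_t)\geq0$ for all $t\in K$. Then $x$ either vanishes on $\ov K$ or is positive on $K$. If $K$ is not spherical, then $x$ vanishes on $\partial K$ and $(x,\alpha_t)=0$ for all $t\in K$.
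\end{lem}
\begin{proof}
If $x_t=0$ for some $t\in K$, then $(x,\alpha_t)\geq0$ forces $x$ to vanish at the neighbours of $t$. This gives the first claim. If $K$ is not spherical, the Perron--Frobenius theorem gives $u\in\bR^K$, positive on $K$, with $(u,\alpha_t)\leq0$ for $t\in K$. Also $(u,\alpha_t)<0$ for $t\in\partial K$. The second claim follows from $0\leq\sum_tu_t(x,\alpha_t)=\sum_tx_t(u,\alpha_t)\leq0$.
\end{proof}

\section{Spherical twists and layers}\label{sec: layers}
In this section and the next, $\Gamma$ is finite and $X\subseteq V$ is fixed. Let $\hV=V\sqcup\{o\}$, with $m_{o,s}=2$ for $s\in X$ and $m_{o,s}=3$ for $s\in V-X$. Vectors, neighbours and boundaries are taken in $\hV$. Only $G$ will act.

\subsection{The action}
For $3\leq m<\infty$, the Temperley--Lieb--Jones category is a spherical fusion category with positive dimensions and simple objects $\Pi_0,\dots,\Pi_{m-2}$. The object $\Pi_1$ has dimension $2\cos(\pi/m)$, and $\Pi_1\otimes\Pi_i\cong\Pi_{i-1}\oplus\Pi_{i+1}$, terms out of range being omitted \cite{Tur}.

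Let $\cC$ be the Deligne product of these categories, with one factor for each pair $\{s,t\}\subseteq\hV$ such that $3\leq m_{s,t}<\infty$. Let $\Lambda$ be its finite set of simple objects and $d$ its dimension function. Let $e_{s,t}$ be $0$ if $m_{s,t}=2$, be $\mathbf 1\oplus\mathbf 1$ if $m_{s,t}=\infty$, and be the object $\Pi_1$ of the corresponding factor otherwise. We regard $e_{t,s}$ as the dual of $e_{s,t}$. Note that $d(e_{s,t})=-(\alpha_s,\alpha_t)$.

We write $\Ext^i(M,N)=\Hom(M,N[i])$ and $\chi=\sum_i(-1)^i\dim\Ext^i$. The {\it tilt} of a heart at a torsion pair $(\cT,\cF)$ is the heart generated under extensions by $\cF[1]$ and $\cT$; it has $(\cF[1],\cT)$ as a torsion pair \cite{HRS}. The next statement is a variant of the construction in \cite{HL}.

\begin{prop}\label{prop: category}
There is a $\bC$-linear triangulated category $\cD$ with a dg enhancement, with exact functors $-\otimes a$ for $a\in\cC$, and with objects $S_{s,\lambda}=S_{s,\mathbf 1}\otimes\lambda$ for $s\in\hV$, $\lambda\in\Lambda$, such that:
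\begin{enumerate}
\item[(a)] $\Ext^i(M,N)\cong\Ext^{2-i}(N,M)^*$, and these spaces are finite-dimensional.
\item[(b)] $\Ext^i(S_{s,\lambda},S_{t,\mu})$ is $\bC$ if $(s,\lambda)=(t,\mu)$ and $i\in\{0,2\}$, is $\cC(\lambda,e_{s,t}\otimes\mu)$ if $s\neq t$ and $i=1$, and is $0$ otherwise. The $S_{s,\lambda}$ are the simple objects of a finite length heart $\cH$ of a bounded t-structure.
\item[(c)] The additive map $M\mapsto[M]\in\bR^{\hV}$ with $[S_{s,\lambda}]=d(\lambda)\alpha_s$ satisfies
$$([M],[N])=\sum_{\lambda\in\Lambda}d(\lambda)\,\chi(M\otimes\lambda,N).$$
\item[(d)] $G$ acts on $\cD$ by autoequivalences, up to isomorphism, commuting with each $-\otimes a$, and $[gM]=g[M]$. A generator $s$ fixes every $M$ with $\Ext^\bullet(S_{s,\lambda},M)=0$ for all $\lambda$. The heart $s\cH$ is the tilt of $\cH$ in which $\cF$ consists of the direct sums of objects $S_{s,\lambda}$.
\end{enumerate}
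\end{prop}
\begin{proof}
Form a graded category with objects $(s,a)$, for $s\in\hV$ and $a\in\cC$. The morphisms $(s,a)\to(s,b)$ form one copy of $\cC(a,b)$ in degree $0$ and one in degree $2$. For $s\neq t$, the morphisms $(s,a)\to(t,b)$ form $\cC(a,e_{s,t}\otimes b)$, in degree $1$. Morphisms of degree $0$ compose with all others as in $\cC$. A composite $(s,a)\to(t,b)\to(s,c)$ of morphisms of degree $1$ is
$$a\to e_{s,t}\otimes b\to e_{s,t}\otimes e_{t,s}\otimes c\to c.$$
Here the last arrow is the evaluation times a sign, and opposite signs are chosen for $(s,t)$ and $(t,s)$. All other composites of morphisms of positive degree are zero.

Let $\cD$ be the homotopy category of finite twisted complexes over this category. Put $S_{s,\lambda}=(s,\lambda)$, and let $\cC$ act by tensoring on the right. As $\cC$ is spherical and semisimple, the trace of endomorphisms of degree $2$ defines a perfect, graded symmetric pairing. It extends to twisted complexes and gives (a). The Ext groups in (b) hold by construction. They show that the $S_{s,\lambda}$ form a simple-minded collection, which gives the heart (see \cite{KY}). It suffices to check (c) on simple objects, where it follows from $\sum_\lambda d(\lambda)\dim\cC(a\otimes\lambda,b)=d(a)d(b)$.

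For fixed $s$, the $S_{s,\lambda}$ are mutually orthogonal spherical objects. The product $\tau_s$ of their twists \cite{ST} sends $M$ to the cone of the evaluation map
$$\bigoplus_\lambda\Hom^\bullet(S_{s,\lambda},M)\otimes S_{s,\lambda}\to M.$$
For $M=(t,b)$ the source is $(s,b)\oplus(s,b)[-2]$ if $t=s$, and $(s,e_{s,t}\otimes b)[-1]$ otherwise, with evaluation given by identity morphisms of $\cC$. So $\tau_s$ commutes with $-\otimes a$.

If $m_{s,t}=2$, then $\tau_s$ and $\tau_t$ commute. If $3\leq m=m_{s,t}<\infty$, the objects $S_{s,\lambda},S_{t,\mu}$ form mutually orthogonal $A_{m-1}$-chains, alternating between $s$ and $t$. The twists along each chain satisfy the relations of the braid group on $m$ strands \cite{ST}. In that group, let $c$ and $c'$ be the products of the odd-numbered and of the even-numbered generators. Both alternating products of $c,c'$ with $m$ factors equal the half twist \cite{BS}. Hence $\tau_s,\tau_t$ satisfy the Artin relation, and we may let $s$ act by $\tau_s^{-1}$.

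Now $sS_{s,\lambda}=S_{s,\lambda}[1]$. For $t\neq s$, the object $sS_{t,\mu}$ is an extension in $\cH$ with subobject $(s,e_{s,t}\otimes\mu)$ and quotient $S_{t,\mu}$, and $\Hom(sS_{t,\mu},S_{s,\lambda})=\Ext^{-1}(S_{t,\mu},S_{s,\lambda})=0$. This gives $[sM]=s[M]$, and shows that $s\cH$ lies in the stated tilt. Nested hearts of bounded t-structures are equal.
\end{proof}

\subsection{The layers}
Let $B=\bigoplus_\lambda S_{o,\lambda}$. It is fixed by $G_X$. For $g\in G$, put $\cH_g=g\cH$, and let the {\it layer} $H^j_g\in\cH_g$ be the $j$-th cohomology object of $B$ for this heart. Set
$$x_j(g)=g^{-1}[H^j_g]\geq0.$$
If $\gamma B\cong B$, then $x_j(\gamma g)=x_j(g)$. The {\it support} $\supp(g)\subseteq\hV$ is the set of vertices at which some $x_j(g)$ is non-zero. An object of $\cH_g$ is a {\it $T$-object} if its composition factors have the form $gS_{t,\lambda}$ with $t\in T$, or equivalently if its class lies in $g\bR^T$. We speak of $T$-subobjects and $T$-quotients accordingly.

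\begin{lem}\label{lem: tilt}
Let $T\subseteq V$, $w\in W_T$, $h\in G$ and $k=h\bw$. Then $\cH_k$ is the tilt of $\cH_h$ at a torsion pair $(\cT,\cF)$ such that $\cF$ consists of $T$-objects. For $t\in T$, the object $kS_{t,\lambda}$ lies in $\cT$ if $\ell(wt)>\ell(w)$, and in $\cF[1]$ otherwise. There are $M^j\in\cT$ and $Q^j\in\cF$ with exact sequences, in $\cH_h$ and $\cH_k$ respectively,
\begin{equation}\label{eq: tilt}
\begin{gathered}
0\to M^j\to H^j_h\to Q^j\to0,\\
0\to Q^{j-1}[1]\to H^j_k\to M^j\to0.
\end{gathered}
\end{equation}
\end{lem}
\begin{proof}
A heart is a tilt of $\cH_h$ exactly when its objects have $\cH_h$-cohomology in degrees $-1,0$ only \cite[Lemma 1.1.2]{Pol}. We induct on $\ell(w)$. If $\cH_k$ is a tilt, its simple object $kS_{t,\lambda}$ lies in $\cT$ or in $\cF[1]$, according to the sign of the root $w\alpha_t$. If $\ell(wt)>\ell(w)$, then $\cH_{kt}$ is generated by objects of $\cH_k$ and the objects $kS_{t,\lambda}[1]\in\cH_h[1]$, so it is again a tilt.

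For $Q\in\cF$ we have $h^{-1}[Q]\geq0\geq k^{-1}[Q]$. These vectors agree outside $T$, so $Q$ is a $T$-object. Finally, \eqref{eq: tilt} is the usual comparison of cohomology under a tilt.
\end{proof}

Taking $w=s$, we obtain
\begin{equation}\label{eq: step}
x_j(gs)=x_j(g)+\big(q_j+q_{j-1}-(x_j(g),\alpha_s)\big)\alpha_s,
\end{equation}
where $[Q^j]=q_j\,g\alpha_s$ and $q_j\geq0$. In particular, {\it the coordinates of $x_j$ outside $T$ are constant on each coset $gG_T$}. Thus $x_0(g)_o=\sum_\lambda d(\lambda)$ for all $g$, and $\supp(g)\subseteq F\cup\{o\}$ if $g\in G_F$.

\begin{lem}\label{lem: layers}
Let $g\in G$.
\begin{enumerate}
\item[(i)] $H^j_g\otimes\lambda$ is a direct summand of a sum of copies of $H^j_g$. If $gS_{t,\lambda}$ is a quotient of $H^j_g$ for one $\lambda$, then it is for every $\lambda$.
\item[(ii)] $\Ext^1(H^i_g,H^j_g)=0$ for $j\leq i$.
\item[(iii)] $\supp(g)$ is connected and contains $o$.
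\end{enumerate}
\end{lem}
\begin{proof}
(i) The first claim holds for $B$, and $-\otimes\lambda$ preserves $\cH_g$. The second follows because every $\mu\in\Lambda$ occurs in some $\lambda\otimes\nu$.

(ii) We argue as in \cite{IU}. The spectral sequence
$$E_2^{p,q}=\bigoplus_i\Ext^p(H^i_g,H^{i+q}_g)\Longrightarrow\Ext^{p+q}(B,B)$$
is concentrated in $0\leq p\leq2$, so the column $p=1$ survives. Since $\Ext^{1+q}(B,B)=0$ for $q=0$ and $q\leq-2$, the corresponding terms vanish. The algebra $\Hom(B,B)=\bC^\Lambda$ acts faithfully on cohomology, so it injects into $E_2^{0,0}$. Hence $E_2^{1,-1}=0$ too.

(iii) Otherwise, by (b), $g^{-1}B$ has a non-zero direct summand whose class has $o$-coordinate zero. But every direct summand is a sum of objects $g^{-1}S_{o,\lambda}$, and these have positive $o$-coordinate.
\end{proof}

\section{Spherical cosets and heights}\label{sec: heights}
Fix $Y\subseteq V$ and a coset $\Omega=g_0G_Y$ such that $\supp(g_0)$ meets $\ov Y$. By Lemma \ref{lem: layers}(iii), the support meets $\partial Y$.

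A {\it cell} is a coset $v=gG_T\subseteq\Omega$ whose {\it type} $T\subseteq Y$ is spherical. Two cells are {\it adjacent} if one contains the other. Any two cells are joined by a path, because $\{g\}\subseteq gG_{\{s\}}\supseteq\{gs\}$.

Let $n(v)$ be the largest $j$ such that $x_j(g)$ does not vanish on $\ov Y-T$, or equivalently such that $p_T(x_j(g))$ does not vanish on $\ov Y$. Let
$$z(v)=p_T\big(x_{n(v)}(g)\big)\geq0.$$
Neither depends on $g\in v$. Choose a linear form $L$ with positive coefficients that is injective on the countable set of vectors $z(v)$. The {\it height} of $v$ is $(n(v),L(z(v)))$, ordered lexicographically.

The integers $n(v)$ are bounded below, since the coordinates on $\partial Y$ are constant on $\Omega$. The coordinates of $x_j(g)$ are sums of numbers $d(\lambda)$, so only finitely many vectors $z(v)$ have $L(z(v))$ below a given bound. Hence the heights are well ordered.

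\subsection{Descent inside a cell}
For $h\in\Omega$, an object of $\cH_h$ is {\it inert} if its class lies in $h\bR^{\hV-\ov Y}$. This subspace does not depend on $h$. All Ext groups between an inert object and a $Y$-object of $\cH_h$ vanish. We say that $h$ is {\it $n$-admissible} if $H^j_h$ is inert for every $j>n$.

\begin{lem}\label{lem: admissible}
Let $v$ be a cell of type $T$ and let $n$ be an integer.
\begin{enumerate}
\item[(i)] Let $h\in v$, $w\in W_T$ and $k=h\bw$. Then $k$ is $n$-admissible if and only if $h$ is $n$-admissible and $Q^n=0$ in \eqref{eq: tilt}.
\item[(ii)] The $n$-admissible elements of $v$ form a downward closed set, and any two of them have an $n$-admissible upper bound in $v$.
\item[(iii)] The cell $v$ contains an $n(v)$-admissible element.
\end{enumerate}
\end{lem}
\begin{proof}
(i) The object $Q^j$ is a $T$-quotient of $H^j_h$, and $Q^j[1]$ is a $T$-subobject of $H^{j+1}_k$. So either condition implies $Q^j=0$ for all $j\geq n$. Then $H^j_h\cong H^j_k$ for $j>n$, and both conditions hold.

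(ii) Downward closure follows from (i). If $hs$ and $ht$ are $n$-admissible, then $H^n_h$ has no non-zero $\{s,t\}$-quotient, so $h\Delta_{\{s,t\}}$ is $n$-admissible by (i). Choose an interval of $v$ containing the two given elements. On its $n$-admissible elements, the relation $h\to hs$ is terminating, and it is locally confluent by (F2). It is therefore confluent, by Newman's lemma. Both elements are reached from the bottom of the interval, and the claim follows.

(iii) Let $k\in v$ be $j$-admissible with $j>n(v)$. Then $H^j_k$ is the direct sum of a $T$-object and an inert object. Put $h=k\Delta_T^{-1}$. By Lemma \ref{lem: tilt}, all $T$-objects of $\cH_k$ lie in $\cF[1]$. So $H^j_h=M^j$ is inert, and $h$ is $(j-1)$-admissible. Repeat this step.
\end{proof}

Now fix a cell $v=gG_T$, and put $n=n(v)$ and $z=z(v)$. {\it Admissible} will mean an $n$-admissible element of $v$. For $k\in v$, write
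$$x_n(k)=z+y(k),\qquad y(k)\in\bR^T.$$
A cell $u\subseteq v$ has $n(u)\geq n$, with equality exactly when $u=kG_I$ for an admissible $k$. In that case
\begin{equation}\label{eq: subcell}
z(u)=z+p_I(y(k))=z+\sum_{t\in T-I}y(k)_t\,p_I(\alpha_t).
\end{equation}
A {\it drop} of $v$ is a pair $(k,t)\in v\times T$ such that $x_j(k)_t=0$ for all $j>n$ and $x_n(k)_t<z_t$. This says exactly that $kG_{T-\{t\}}$ is lower than $v$. By \eqref{eq: subcell}, every lower subcell of $v$ lies in one of this form.

Let $\bE=g\bR^T$, a Euclidean space. Each $k\in v$ has a closed chamber
$$C_k=\{\theta\in\bE:(\theta,k\alpha_t)\geq0\text{ for all }t\in T\}.$$
Let $h$ be admissible. The elements $k=h\bw^{-1}$, $w\in W_T$, are said to be {\it under} $h$. They are admissible, and their chambers tile $\bE$. For $\theta\in\bE$, choose $k$ under $h$ with $\theta\in C_k$, and put
$$c_h(\theta)=kG_I,\qquad I=\{t\in T:(\theta,k\alpha_t)=0\}.$$
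The possible choices of $w$ form a coset $W_Iw_0$ with $w_0$ shortest, and their lifts lie in $G_I\bw_0$. So $c_h(\theta)$ is well defined. Finally, let
$$f_h(\theta)=\max\{(\theta,[H^n_h/U]):U\text{ a $T$-subobject of }H^n_h\}.$$
Only finitely many classes occur, so $f_h$ is continuous, convex and positively homogeneous. (Support functions of this kind also appear in \cite{BKT}.)

\begin{lem}\label{lem: convex}
Let $h$ be admissible.
\begin{enumerate}
\item[(i)] If $k$ is under $h$ and $\theta\in C_k$, then $f_h(\theta)=(\theta,ky(k))$.
\end{enumerate}
Suppose also that $hs$ is admissible, where $s\in T$, and put $\beta=h\alpha_s$.
\begin{enumerate}
\item[(ii)] If $(\theta,\beta)\geq0$, then $\theta\in C_k$ for some $k$ under both $h$ and $hs$. Hence $f_{hs}(\theta)=f_h(\theta)$ and $c_{hs}(\theta)=c_h(\theta)$.
\item[(iii)] If $(\theta,\beta)\leq0$, then the reflected point $\theta'=\theta-(\theta,\beta)\beta$ satisfies $f_h(\theta')\leq f_h(\theta)$.
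\end{enumerate}
\end{lem}
\begin{proof}
(i) Apply Lemmas \ref{lem: tilt} and \ref{lem: admissible}(i) to $h=k\bw$. They give $H^n_k=H^n_h/U_0$, where $U_0\in\cF[1]$ is the torsion part of $H^n_h$ for the torsion pair $(\cF[1],\cT)$ of $\cH_h$. Let $U$ be any $T$-subobject of $H^n_h$. Then $U/(U\cap U_0)$ is a $T$-object in $\cT\subseteq\cH_k$, so it pairs non-negatively with $\theta$. Likewise $U_0/(U\cap U_0)$ is in $\cF[1]$, so it pairs non-positively with $\theta$. Thus $(\theta,[U])\geq(\theta,[U_0])$, and $f_h(\theta)=(\theta,[H^n_k])$. It remains to note that $kz$ is orthogonal to $\bE$.

(ii) Choose $k=h\bw^{-1}$ so that $C_k$ contains $\theta$ and lies on the positive side of $\beta=kw\alpha_s$. Then $\ell(ws)>\ell(w)$, so $k$ is under $hs$.

(iii) Let $M=H^n_h/U$ realize $f_h(\theta')$. As $hs$ is admissible, $M$ has no quotient $hS_{s,\lambda}$, so $\Ext^2(hS_{s,\lambda},M)=0$. By Proposition \ref{prop: category}(c),
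$$(\beta,[M])\leq a,\qquad\text{where }a=\sum_\lambda d(\lambda)\dim\Hom(hS_{s,\lambda},M).$$
The socle of $M$ contains a subobject of class $a\beta$. Let $M'$ be the quotient by it. Then
$$f_h(\theta')=(\theta,[M])-(\theta,\beta)(\beta,[M])\leq(\theta,[M])-(\theta,\beta)a=(\theta,[M']),$$
and the last term is at most $f_h(\theta)$.
\end{proof}

Write $\Theta(v)$ for the group of all $\gamma\in G$ with $\gamma v=v$ and $\gamma B\cong B$.

\begin{prop}\label{prop: descent}
Suppose that $v$ has a lower subcell.
\begin{enumerate}
\item[(i)] Some lower subcell of $v$ is invariant under $\Theta(v)$.
\item[(ii)] Any two lower subcells of $v$ are joined by a path of lower subcells.
\end{enumerate}
\end{prop}
\begin{proof}
For admissible $h$, let $\mu_h$ be the minimum of $f_h$ on the unit sphere. Some $\mu_h$ is negative: there is a drop $(k,t)$ with $k$ admissible, and $f_k(k\omega^T_t)=y(k)_t<0$.

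If $\mu_h<0$, the minimum is attained at a unique point $\theta_h$, since rescaling the midpoint of two such points would give a smaller value. If moreover $hs$ is admissible, uniqueness and Lemma \ref{lem: convex}(iii) give
\begin{equation}\label{eq: side}
(\theta_h,h\alpha_s)\geq0.
\end{equation}
So Lemma \ref{lem: convex}(ii) applies to $\theta_h$, and $\mu_{hs}\leq\mu_h$.

(i) Suppose that $\mu_h<0$, and write $u_h=c_h(\theta_h)=kG_I$ with $k$ under $h$ and $\theta_h\in C_k$. The point $\theta_h$ lies in the relative interior of a face of $C_k$, and it minimizes $(\,\cdot\,,ky(k))$ among the unit vectors of that face. Hence the projection of $ky(k)$ to the span of the face is a multiple of $\theta_h$, that is,
$$p_I(y(k))=\mu_h\,k^{-1}\theta_h.$$
The vector $k^{-1}\theta_h$ is a non-negative combination of the $\omega^T_t$. By \eqref{eq: subcell}, we get $z(u_h)\leq z$ and $\|z-z(u_h)\|=|\mu_h|$. So $u_h$ is lower than $v$, and the negative numbers $\mu_h$ take only finitely many values.

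Call $h$ {\it optimal} if $\mu_h$ is the least of these values. If $h$ is optimal and $hs$ is admissible, then $hs$ is optimal, $\theta_{hs}=\theta_h$ and $u_{hs}=u_h$. By Lemma \ref{lem: admissible}(ii), the cell $u_h$ is therefore the same for all optimal $h$. An element $\gamma\in\Theta(v)$ permutes the optimal elements, and $u_{\gamma h}=\gamma u_h$. So this cell is invariant.

(ii) Consider the path components of the set of lower subcells. Let $k$ be admissible, with some $y(k)_t<0$. By \eqref{eq: subcell}, each lower subcell containing $k$ lies in some $kG_{T-\{t\}}$ with $y(k)_t<0$. All of the latter contain the lower cell $kG_I$, where $I=\{t\in T:y(k)_t\geq0\}$. So the lower subcells containing $k$ lie in one component $\kappa(k)$.

Let $k,k'$ be under $h$, and let $\theta\in C_k\cap C_{k'}$ have $f_h(\theta)<0$. By Lemma \ref{lem: convex}(i), some $t$ has $y(k)_t<0$ and $(\theta,k\alpha_t)>0$. The lower cell $kG_{T-\{t\}}$ contains $c_h(\theta)$, hence $k'$, and so $\kappa(k)=\kappa(k')$. The set $\{f_h<0\}$ is convex. Therefore $\kappa(k)$ takes a single value $\kappa_h$ on all $k$ under $h$ whose chambers meet this set.

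If $\mu_h<0$ and $hs$ is admissible, then \eqref{eq: side} and Lemma \ref{lem: convex}(ii) give $\kappa_{hs}=\kappa_h$. By Lemma \ref{lem: admissible}(ii), all the $\kappa_h$ coincide. Finally, every lower subcell contains an admissible $k$ with some $y(k)_t<0$, and then it belongs to $\kappa(k)=\kappa_k$.
\end{proof}

The next lemma corresponds to the null-layer obstruction of \cite{O1,O2}.

\begin{lem}\label{lem: null}
Let $v$ be a cell such that $z=z(v)$ vanishes on $\partial Y$ and $(z,\alpha_t)=0$ for all $t\in Y$. Then $v$ has a drop.
\end{lem}
\begin{proof}
Let $v=gG_T$ be a counterexample with $|T|$ minimal. If $y(k)_t=0$ for an admissible $k$, then $kG_{T-\{t\}}$ has the same $n$ and $z$, and it is a smaller counterexample. So $y(k)_t>0$ for all admissible $k$ and all $t\in T$. By Lemma \ref{lem: convex}(i), $f_h(\theta)>0$ for all admissible $h$ and all $\theta\neq0$.

Let $z'\neq0$ be the component of $z$ in $\bR^Y$, and put $\delta=gz'$. Let $h$ be admissible. Then $\delta=hz'$, and $(\delta,[N])\leq0$ for every $N\in\cH_h$. The layer $H^n_h$ is the direct sum of an inert object and a $Y$-object $H\neq0$. The function $f_h$ is the support function of the convex hull of the points $[H/U]-\delta\in\bE$, where $U$ runs over the $T$-subobjects of $H$. So $0$ is an interior point of this hull. It follows that:
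\begin{itemize}
\item $\delta$ is a convex combination of all the classes $[H/U]$, with positive coefficients;
\item for each $t\in T$, some $hS_{t,\lambda}$ is a composition factor of the largest $T$-subobject of $H$, and hence embeds in some $H/U$.
\end{itemize}

{\bf Claim:} if $j\leq n$ and $N=H^j_h$ has no non-zero $T$-subobject, then $j<n$ and $N$ has no non-zero $T$-quotient.

We have $\Hom(U,N)=0$, and $\Ext^1(H,N)=0$ by Lemma \ref{lem: layers}(ii). So $\Ext^1(H/U,N)=0$. By duality and Lemma \ref{lem: layers}(i), $\Ext^1(N\otimes\lambda,H/U)=0$ for all $\lambda$. Proposition \ref{prop: category}(c) now gives
$$([N],[H/U])\geq\dim\Hom(N,H/U).$$
Since $([N],\delta)\leq0$, the first item forces $\Hom(N,H/U)=0$ for every $U$. Taking $U=0$ shows that $j\neq n$. The second item and Lemma \ref{lem: layers}(i) show that $N$ has no non-zero $T$-quotient. This proves the claim.

By the claim, there is a least $j(h)\leq n$ such that $H^{j(h)}_h$ has a non-zero $T$-subobject. Choose an admissible $h$ with $j=j(h)$ as large as possible. Then choose $w\in W_T$ of maximal length such that $k=h\bw$ is admissible.

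In \eqref{eq: tilt}, the claim gives $Q^i=0$ for $i<j$. So $H^i_k=H^i_h$ for $i<j$, and $H^j_k=M^j\in\cH_h$. A simple $T$-object of $\cH_k$ is either a $T$-object of $\cH_h$ or lies in $\cH_h[1]$. In both cases it has no non-zero map to $H^i_h$ for $i<j$. Thus $j(k)\geq j$, and so $j(k)=j$.

Let $S=kS_{t,\lambda}$ be a subobject of $H^j_k$, with $t\in T$. As $H^j_k\in\cH_h$, we have $S\notin\cH_h[1]$, and so $\ell(wt)>\ell(w)$. By the choice of $w$, the element $kt$ is not admissible. Hence $S$ is a quotient of $H^n_k$, by Lemmas \ref{lem: admissible}(i) and \ref{lem: layers}(i). The higher layers are inert, so the quotient map is induced by a morphism $B\to S[-n]$.

By the claim applied to $k$, we have $\Ext^2(S,H^{j-1}_k)=\Hom(H^{j-1}_k,S)^*=0$. Ext groups of degree greater than $2$ vanish on a heart. So the inclusion $S\to H^j_k$ is induced by a morphism $S[-j]\to B$. The composite
$$B\to S[-n]\to B[j-n]$$
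is non-zero on cohomology. Since $B$ has no negative self-extensions, $j=n$. The composite is then a non-zero element of $\Hom(B,B)=\bC^\Lambda$, so some $S_{o,\mu}$ is a direct summand of the indecomposable object $S[-n]$. This is impossible, because $[S]$ has $o$-coordinate zero.
\end{proof}

\subsection{Cells of least height}
Cells of least height will be called {\it minimal}. They share a vector $z_{\min}$, and we put $Y_0=\{t\in Y:(z_{\min},\alpha_t)=0\}$.

\begin{thm}\label{thm: minima}
With this notation:
\begin{enumerate}
\item[(i)] The minimal cells lie in a single coset of $G_{Y_0}$.
\item[(ii)] Every cell $v=gG_T$ is joined to a minimal cell by a path of $\Theta(v)$-invariant cells whose types are contained in $T\cup\supp(g)$.
\item[(iii)] If $Y$ is connected and $Y_0=Y$, then $Y$ is spherical and $Y\subseteq\supp(g_0)$.
\end{enumerate}
\end{thm}
\begin{proof}
Let $\Sigma$ be a {\it plateau}, that is, a maximal path-connected set of cells of equal height. Its cells share $n$ and $z$, and {\it lower} will mean lower than them. An {\it exit} is a lower cell adjacent to a cell of $\Sigma$. We first prove:
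\begin{enumerate}
\item[($*$)] Any two exits are joined by a path of lower cells. If there is an exit, then every $v=gG_T\in\Sigma$ is joined to a lower cell by a path of $\Theta(v)$-invariant cells with types in $T\cup\{t:z_t>0\}$.
\end{enumerate}
Put
$$R=\{t\in Y:(z,\alpha_t)>0\},\qquad J=\{t\in Y:z_t>0,\ (z,\alpha_t)=0\}.$$
Note that $z$ is positive on $R$. Let $v=gG_T\in\Sigma$. A cell $v'=gG_{T'}\supseteq v$ is lower exactly when $L(p_{T'}z)<L(z)$. Indeed, either $n(v')=n$ and $z(v')=p_{T'}z$, or $n(v')<n$ and $p_{T'}z$ is obtained from $z$ by erasing its coordinates in $\ov Y$. By the formula for $p_{T'}$, the cell $v'$ can be lower only if $T'$ meets $R$, and it is lower if moreover $T'\subseteq T\cup R$.

{\bf Case 1: $R\neq\emptyset$.} A component of $T\cup R$ that meets $R$ is spherical by Lemma \ref{lem: PF}, and the other components lie in $T$. So $v^R=gG_{T\cup R}$ is a lower, $\Theta(v)$-invariant cell. It contains every subcell of $v$. A lower cell $gG_{T'}\supseteq v$ is joined to $v^R$ through the lower cell $gG_{T\cup(T'\cap R)}$. Adjacent cells of $\Sigma$ give adjacent cells $v^R$. This proves ($*$).

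In the remaining cases $R=\emptyset$, so every exit is a subcell of a cell of $\Sigma$. Also, a vertex $t\in T-J$ has $z_t=(z,\alpha_t)=0$, so it has no neighbour in $J$.

{\bf Case 2: $R=\emptyset$ and $J$ has a non-spherical component $K$.} By Lemma \ref{lem: PF}, $z$ vanishes on $\partial K$. Moreover $T\cap\partial K=\emptyset$. Consider $gG_{T\cap K}$ as a cell of $gG_K$, with $K$ in the role of $Y$. Its integer is $n$, and its vector agrees with $z$ on $\ov K$. By Lemma \ref{lem: null} it has a drop, which is also a drop of $v$. So every cell of $\Sigma$ has a lower subcell. If $v\subseteq v'$ are in $\Sigma$, the lower subcells of $v$ are among those of $v'$. Now ($*$) follows from Proposition \ref{prop: descent}.

{\bf Case 3: $R=\emptyset$ and $J$ is spherical.} Here $G_{T\cup J}=G_J\times G_{T-J}$, and $v^J=gG_{T\cup J}$ is a $\Theta(v)$-invariant cell of $\Sigma$. A drop $(k,t)$ of $v^J$ has $z_t>0$, so $t\in J$. It remains a drop when $k$ is multiplied on the right by an element of $G_{T-J}$. Hence $v^J$ has a drop if and only if it has one with $k\in gG_J$ and $t\in J$. For $v\subseteq v'$ in $\Sigma$ and $g\in v$, this condition is the same for $v^J$ and $(v')^J$. So either there is no exit, or every $v^J$ has a lower subcell. In the latter case ($*$) follows from Proposition \ref{prop: descent}, applied to the cells $v^J$.

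Now join an arbitrary cell $v$ to a given minimal cell, by a path whose greatest height $c$ is as small as possible. If $c$ exceeded the height of $v$, then ($*$) would let us replace each maximal run of cells of height $c$ by lower cells. So $c$ is the height of $v$.

If $v$ is minimal, the path consists of minimal cells. Their types lie in $Y_0$, and (i) follows.

If $v$ is not minimal, the path shows that its plateau has an exit. By ($*$), a $\Theta(v)$-invariant path leads from $v$ to a lower cell $u$, and $\Theta(v)\leqslant\Theta(u)$. Since heights are well ordered, repeating this step reaches a minimal cell. Let $F=(T\cup\supp(g))\cap V$. The vector of a cell contained in $gG_F$ vanishes outside $F\cup\{o\}$, so the whole path stays in $gG_F$. This proves (ii).

For (iii), Lemma \ref{lem: PF} shows that $z_{\min}$ is positive on $Y$. The preceding paragraph, applied to $\{g_0\}$, shows that $z_{\min}$ vanishes outside $\supp(g_0)$. If $Y$ were not spherical, Lemmas \ref{lem: PF} and \ref{lem: null} would give a cell lower than a minimal one.
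\end{proof}

\begin{cor}\label{cor: path}
The stabilizer of $B$ in $G$ is $G_X$. Every coset $gG_T$ with $T$ spherical is joined to a coset contained in $G_X$ by a path of cosets of spherical type, all invariant under $G_X\cap gG_Tg^{-1}$, with types contained in $T\cup\supp(g)$.
\end{cor}
\begin{proof}
We may assume that $X\neq V$. Take $Y=V$ and $\Omega=G$, so that $o\in\partial Y$. Every cell has $n(v)\geq0$, and if $n(v)=0$ then $z(v)\geq[B]$. So $\{1\}$ is minimal, $z_{\min}=[B]$ and $Y_0=X$. By Theorem \ref{thm: minima}(i), all minimal cells lie in $G_X$. If $\gamma B\cong B$, then $\{\gamma\}$ is minimal, so $\gamma\in G_X$. The path is given by Theorem \ref{thm: minima}(ii).
\end{proof}

\section{Intersection of parabolics}\label{sec: intersection}
From now on $\Gamma$ is arbitrary unless stated otherwise. By (F1), the previous sections can be applied to any finite induced subgraph, with $X$ replaced by its intersection with that subgraph.

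\begin{lem}\label{lem: support}
Let $\Gamma$ be finite, $g\in G$ and $K\subseteq V$ connected. If $\supp(g)$ misses $\ov K$, then $gG_Kg^{-1}\leqslant G_X$. If $gG_Kg^{-1}\leqslant G_X$ and $\supp(g)$ meets $\ov K$, then $K$ is spherical and $K\subseteq\supp(g)$.
\end{lem}
\begin{proof}
In the first case, every $s\in K$ fixes $g^{-1}B$, and Corollary \ref{cor: path} applies. In the second, $x_j(gs)=x_j(g)$ for all $s\in K$. By \eqref{eq: step}, the vector $x=\sum_jx_j(g)$ has $(x,\alpha_s)\geq0$ for $s\in K$. It does not vanish on $\partial K$, by Lemma \ref{lem: layers}(iii). Now apply Lemma \ref{lem: PF}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: ribbon}]
One implication is clear. Suppose that $gG_Zg^{-1}\leqslant G_X$, and choose a finite set $F$ with $g\in G_F$. Let $Z_0$ be the union of the components of $Z$ that are spherical and contained in $F$. Put $Z^*=Z-Z_0$ and $F^*=F-\ov{Z^*}$, so that $Z_0\subseteq F^*$.

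Each vertex of $Z^*$ lies in a finite connected subset of $Z^*$ that is either non-spherical or not contained in $F$. Choose a finite union $Z'$ of such subsets, large enough that $\ov{Z'}\cap F=\ov{Z^*}\cap F$, and that $Z'\not\subseteq X$ if $Z^*\not\subseteq X$. We work in the subgraph induced by $F\cup Z'$. By Lemma \ref{lem: support}, $\supp(g)$ misses $\ov{Z'}$. Since $o\in\supp(g)$, we get $Z'\subseteq X$, and hence $Z^*\subseteq X$. We also get $\supp(g)\subseteq F^*\cup\{o\}$.

By Corollary \ref{cor: path}, there is a path $v_0=gG_{Z_0},v_1,\dots,v_l\subseteq G_X$ of cosets invariant under $gG_{Z_0}g^{-1}$, with spherical types $T_i\subseteq F^*$. We construct ribbons $r_i$ of the subgraph induced by $F^*$, from $Z_0$ to subsets $Z_i\subseteq T_i$, such that $gr_i^{-1}\in v_i$.

Take $r_0=1$. If $v_i\subseteq v_{i+1}$, take $r_{i+1}=r_i$. Otherwise $v_{i+1}=gr_i^{-1}k^{-1}G_{T_{i+1}}$ with $k\in G_{T_i}$ and $T_{i+1}\subseteq T_i$. The invariance of $v_{i+1}$ says that $kG_{Z_i}k^{-1}\leqslant G_{T_{i+1}}$. By (F4), $k=a'r'$, where $a'\in G_{T_{i+1}}$ and $r'$ is a ribbon of $G_{T_i}$ from $Z_i$ to a subset of $T_{i+1}$. Take $r_{i+1}=r'r_i$.

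At the end, $a=gr_l^{-1}$ lies in $G_X$, and $Z_l\subseteq T_l\subseteq X$. No vertex of $F^*$ belongs to $Z^*$ or has a neighbour in it. So $r_l$ is also a ribbon from $Z=Z_0\cup Z^*$ to $Z_l\cup Z^*\subseteq X$.
\end{proof}

Theorem \ref{thm: ribbon} has the following immediate consequence, which for finite $\Gamma$ is known from \cite{BP}.

\begin{cor}\label{cor: rank}
Let $P\leqslant P'$ be parabolic subgroups of $G$. Then $P$ is a parabolic subgroup of the Artin group $P'$, and its rank is at most that of $P'$. If the two ranks are finite and equal, then $P=P'$.
\end{cor}

The next proposition recovers the theorem of \cite{O1}, with a control on the conjugating element that will let us pass to infinite graphs.

\begin{prop}\label{prop: finite}
Let $\Gamma$ be finite, $X,Y,F\subseteq V$ and $g\in G_F$. There are $b\in G_{Y\cap F}$ and $Z\subseteq Y$ such that $G_X\cap gG_Yg^{-1}=gbG_Z(gb)^{-1}$.
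\end{prop}
\begin{proof}
Put $P=G_X\cap gG_Yg^{-1}$. We induct on $|Y|$.

Suppose first that $Y$ has a component $K$ such that $\ov K$ meets $\supp(g)$, and that $K$ is non-spherical or not contained in $F$. Apply Theorem \ref{thm: minima} to $\Omega=gG_K$. By (i) and (iii), the minimal cells lie in a coset $gbG_{K_0}$ with $K_0\subsetneq K$. By (ii), applied to $\{g\}$, we can take $b\in G_{K\cap F}$.

Let $g\gamma\gamma'g^{-1}\in P$, with $\gamma\in G_K$ and $\gamma'\in G_{Y-K}$. For $k\in G_K$ we have $x_j(gk)=x_j(g\gamma k\gamma')$. So $x_j(gk)$ and $x_j(g\gamma k)$ agree on $K$. They also agree outside $K$, since both $gk$ and $g\gamma k$ lie in $\Omega$. Thus $g\gamma g^{-1}$ preserves heights on $\Omega$, and it must preserve $gbG_{K_0}$. It follows that
$$P=G_X\cap gbG_{K_0\cup(Y-K)}(gb)^{-1},$$
and induction applies because $gb\in G_F$.

Otherwise, let $Y^*$ be the union of the components $K$ of $Y$ such that $\ov K$ misses $\supp(g)$. Then $T=Y-Y^*$ is spherical and contained in $F$. By Lemma \ref{lem: support},
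$$P=P'\times gG_{Y^*}g^{-1},\qquad P'=G_X\cap gG_Tg^{-1}.$$
Take the path $v_0=gG_T,\dots,v_l\subseteq G_X$ of Corollary \ref{cor: path}, and let $P_i$ be the stabilizer of $v_i$. Then $P'=P_0\cap\dots\cap P_l$. The $P_i$ are parabolic subgroups of spherical type, and consecutive ones are nested. By (F3) and Corollary \ref{cor: rank}, descending induction on $i$ shows that $P_i\cap\dots\cap P_l$ is a parabolic subgroup of $P_i$. So $P'=gbG_{Z'}(gb)^{-1}$ with $b\in G_T$ and $Z'\subseteq T$. Take $Z=Z'\cup Y^*$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: main}]
Put $P=G_X\cap gG_Yg^{-1}$, and choose a finite set $F$ with $g\in G_F$. For $b\in G_{Y\cap F}$, let
$$Z(b)=\{t\in Y:gb\,t\,(gb)^{-1}\in G_X\}.$$
For a finite set $F'\supseteq F$, we always have
\begin{equation}\label{eq: good}
gb\,G_{Z(b)\cap F'}(gb)^{-1}\leqslant P\cap G_{F'}.
\end{equation}
Call $b$ {\it good for} $F'$ if equality holds. By Proposition \ref{prop: finite} and (F1), some $b$ is good for $F'$, and it is then good for every set between $F$ and $F'$.

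Call two vertices of $Y-F$ {\it alike} if they have the same neighbours in $F$ and both or neither lie in $X$. There are finitely many classes of alike vertices. Apply Lemma \ref{lem: support} in the subgraph induced by $F\cup\{t,t'\}$, where $t,t'$ are alike. It shows that $t\in Z(b)$ exactly when $t$ has no neighbour in $\supp(gb)\subseteq F\cup\{o\}$, and likewise for $t'$. So $Z(b)-F$ is a union of classes.

Choose a finite set $F_1\supseteq F$ meeting every class, and let $b$ be good for $F_1$. Let $F'\supseteq F_1$ be finite and let $b'$ be good for $F'$. Both $b$ and $b'$ are good for $F$, and for $F\cup\{t\}$ whenever $t\in F_1$. Comparing ranks, we get $|Z(b)\cap F|=|Z(b')\cap F|$ and $Z(b)-F=Z(b')-F$. So the two sides of \eqref{eq: good} are parabolic subgroups of the same finite rank, and they are equal by Corollary \ref{cor: rank}. Taking the union over $F'$ gives $P=gbG_{Z(b)}(gb)^{-1}$.

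By Theorem \ref{thm: ribbon}, $gb=ar$, where $a\in G_X$ and $r$ is a ribbon from $Z(b)$ to some $Z'\subseteq X$. Then $r\in G_XgG_Y$, and
$$G_X\cap rG_Yr^{-1}=a^{-1}Pa=G_{Z'}.$$
Finally $Z'\subseteq X\cap rYr^{-1}\subseteq V\cap G_{Z'}=Z'$, so $Z'=X\cap rYr^{-1}$.
\end{proof}

\begin{cor}\label{cor: arbitrary}
The intersection of a family of parabolic subgroups is parabolic if the family is finite or has a member of finite rank. In general it need not be parabolic.
\end{cor}
\begin{proof}
Finite families are covered by Theorem \ref{thm: main}. If some member has finite rank, choose a finite subfamily whose intersection has least rank. By Corollary \ref{cor: rank}, this intersection lies in every member.

For the last assertion (compare \cite{Nui} for Coxeter groups), let $G$ be the restricted direct product of the free groups $\langle a_i,b_i\rangle$, $i\in\mathbb N$. The parabolic subgroups $a_iG_{V-\{a_i\}}a_i^{-1}$ intersect in $\bigoplus_i\langle a_ib_ia_i^{-1}\rangle$. This is not parabolic, since a parabolic subgroup has standard image in all but finitely many factors.
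\end{proof}

Let $\Rib(Z)$ be the group of ribbons from $Z$ to $Z$. Part (ii) below uses that Artin groups of finite rank are torsion-free, which is a consequence of the $K(\pi,1)$ theorem of the preprint \cite{O2}. Nothing else in this paper depends on that theorem.

\begin{cor}\label{cor: normalizer}
Let $\Gamma$ be any Artin graph.
\begin{enumerate}
\item[(i)] For every $Z\subseteq V$, the normalizer of $G_Z$ is $G_Z\rtimes\Rib(Z)$.
\item[(ii)] If $P$ is parabolic and $g^k\in P$ for some $k\neq0$, then $g\in P$.
\end{enumerate}
\end{cor}
\begin{proof}
(i) Theorem \ref{thm: ribbon} and (F1) show that the normalizer is $G_Z\Rib(Z)$. We use the set-theoretic retractions $\pi_Z\colon G\to G_Z$ of \cite[Sections 2 and 3]{DGM}. If $e$ is an elementary ribbon, or the inverse of one, going from $Z$ to $Z'$, they satisfy $\pi_{Z'}(eg)=e\pi_Z(g)e^{-1}$ for all $g\in G$. So $\pi_Z$ is trivial on $\Rib(Z)$. It is the identity on $G_Z$, and hence $G_Z\cap\Rib(Z)=1$.

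(ii) By Corollary \ref{cor: arbitrary}, there is a smallest parabolic subgroup containing $g^k$. It lies in $P$ and is normalized by $g$. After conjugating, we may assume that it is $G_Z$. By (i), $g=ar$ with $a\in G_Z$, $r\in\Rib(Z)$ and $r^k=1$. The element $r$ lies in an Artin group of finite rank, so $r=1$ and $g\in G_Z\leqslant P$.
\end{proof}

\end{document}
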